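# Modular wall-crossings from stable varieties to Chow quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study projective varieties carrying a linear series, which are semi-log canonical along its base locus and may have arbitrary reduced singularities elsewhere. Once the series is framed, the limits of a given family form a proper Deligne–Mumford stack with projective coarse space. Varying the GIT quotient by the change of frame joins the KSBA compactification to the Chow quotient through finitely many modular wall-crossings, in every dimension. In particular, this connects $\overline M_g$ with the Chow quotient of canonical curves for every $g\ge3$. In genus one we recover Smyth's $m$-stable curves.

## 1. Introduction

We show that the two classical ways of compactifying a moduli space of varieties, by stable pairs and by invariant theory, lie at the two ends of a single family of moduli problems.

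We work over $\mathbb C$. Fix a projective family of plt pairs $(X,\Delta)$ of dimension $n\geq1$ over a variety $S$, with an ample $\mathbb Q$-Cartier integral divisor $H$ and a linear series $V$, such that
$$K_X+\Delta\sim_{\mathbb Q}aH\quad(a>0),\qquad V\subseteq H^0(X,H),\qquad \dim V=r\ge1.$$
We let its members degenerate to *quasi-stable* quadruples $(X,L,s,V)$. Here $X$ is reduced, $L$ is an ample $\mathbb Q$-line bundle with a series $V$, and $s\colon\omega_X\to L^a$ is a map. Near the base locus of $V$, and only there, we require $s$ to be the inclusion $\omega_X\to\omega_X(\Delta)$ of a semi-log canonical (slc) pair.

The stack $\mathcal Q$ of these limits carries the classes $\kappa=\langle L^{n+1}\rangle$ and $\lambda=\det V$. Let $\mathcal M(c)\subseteq\mathcal Q$ be the semistable locus of $\kappa-c\lambda$, where ties are broken by a small perturbation of $\kappa$ (Definition 5.2).

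**Theorem.** *There are rational numbers $0=c_0<\dots<c_N$ such that $\mathcal M(c)$ is non-empty exactly for $c\in[0,c_N]$. It is then open in $\mathcal Q$, and it has an irreducible projective good moduli space $M(c)$. Moreover:*

1. *$\mathcal M(c)$ is constant on each interval $(c_i,c_{i+1})$. There are open immersions $\mathcal M(c_i^-)\subseteq\mathcal M(c_i)\supseteq\mathcal M(c_i^+)$. The induced morphisms $M(c_i^\pm)\to M(c_i)$ are birational for $0<i<N$.*
2. *$M(0)$ is the KSBA compactification of the family. The morphism $M(0^+)\to M(0)$ is birational if the general pair determines its linear series.*
3. *Suppose that, on the general member, $V$ is basepoint-free and the image cycle in $\mathbb P^{r-1}$ is Chow stable. Then $c_N=(n+1)H^n/r$, and $M(c_N)$ maps onto the closure $M^{\rm Chow}$ of the family in $\operatorname{Chow}(\mathbb P^{r-1})/\!/\mathrm{SL}_r$. The composite $M(c_N^-)\to M^{\rm Chow}$ is birational if the general member is determined by its cycle.*

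**Corollary.** *In each of the following cases, a finite chain of modular wall-crossings, followed by a birational morphism, leads from the first space to the second:*

- *$\overline M_g$ and the Chow quotient of canonical curves, for every $g\ge3$;*
- *the KSBA and GIT compactifications of degree $d$ hypersurfaces in $\mathbb P^{n+1}$, for every $d\geq n+3$;*
- *the KSBA compactification of an irreducible family of canonically polarised manifolds and the Chow quotient of their $\nu$-canonical models, for $\nu\gg0$.*

In general $s$ may vanish on some components of a semistable object. For the canonical series this does not happen below the slope $c=2$, up to the perturbation (Theorem 6.3). In that range we obtain, in every dimension, projective compactifications by canonically polarised $\mathbb Q$-Gorenstein degenerations, which are not required to be slc.

### 1.1. From $m$-stable curves to Chow quotients

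Smyth [Smy11] in genus one, and Battistella [Bat22] in genus two, compactified $\mathcal M_{g,l}$ by forbidding subcurves with few special points and allowing Gorenstein singularities with few branches. Both constructions rest on a classification of the singularities and their stable tails, which is not available in general.

The Hassett–Keel program organises such exchanges by the divisors $K+\alpha\delta$ on $\overline{\mathcal M}_g$. For the canonical series, our class $\kappa-c\lambda=(12-c)\lambda-\delta$ corresponds to $\alpha=(11-2c)/(12-c)$. The Chow quotient of canonical curves sits at $\alpha=(3g+8)/(8g+4)$.

The program reaches this quotient for $g=3$ [HL10] and $g=4$ [ADLW25]. In arbitrary genus, the log canonical models have been described down to $\alpha=2/3-\epsilon$, that is $c=9/4+\epsilon$ [HH13, AFS17]. See [AFS16] for predictions, and [AHL26, TV26, GMP26] for recent work.

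### 1.2. Rescaling differentials

Consider a regular smoothing over $\mathbb C[[t]]$ of a pointed curve made of an elliptic core $E$ and $m$ rational tails. Let $\eta$ generate the Hodge bundle. Then $t^{-1}\eta$ has a pole along $E$. It trivialises $\omega(E)$ near $E$, and contracting $E$ produces an elliptic $m$-fold point whose dualising sheaf is generated by $t^{-1}\eta$. So the new singularity lies away from the zeros of the differential.

Now rescale both differentials of a genus two tail $E$. The bundle $L=\omega(E)$ has degree two on $E$, so nothing is contracted. We keep $E$, and record the map $s\colon\omega\to L$, which vanishes on it. Allowing this one phenomenon gives a proper moduli problem without classifying any singularities.

### 1.3. Relation to other work

The idea that a differential governs a Gorenstein contraction of a curve comes from [RSW19, Bat22, BC23, BB23, CC24]. Imposing conditions only along a base locus is modelled on quasimaps [CKM14]. Away from the base locus, our objects are the branchvarieties of Alexeev and Knutson [AlK10], whose moduli space was shown to be projective, in the equidimensional case, in [HFJ24].

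Master spaces are due to Thaddeus [Tha96], and our route to boundedness follows Karu [Kar00]. Wang and Xu [WX14] compared KSBA and Chow limits by minimising heights. The wall-crossings of [ADL19, ABIP23, MZ23] vary the coefficients of a boundary and stay within slc singularities.

### 1.4. Plan of the paper

Section 2 introduces the stack $Y$ of framed quasi-stable varieties. We prove that it is proper in Section 3, and that its coarse space is projective in Section 4. The Theorem follows in Section 5. Section 6 derives inequalities on tails and singularities, which extend the two conditions of $m$-stability to all genera and dimensions.

### 1.5. Questions left open

We do not list the walls. We also do not claim that, for curves, $M(c)$ is the log canonical model of the corresponding slope.

## 2. Framed varieties

### 2.1. A recap on locally stable families

Let $\pi\colon X\to T$ be a dominant morphism from a normal variety to a smooth one. Let $\Delta\ge0$ be such that $K_X+\Delta$ is $\mathbb Q$-Cartier, and let $x\in X_t$. The following are equivalent [Kol23, 4.54–4.55]:

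- (i) $(X,\Delta+\pi^*D)$ is lc near $x$ for every snc divisor $D$ through $t$.
- (ii) This holds when $D$ is the union of the coordinate hyperplanes of one coordinate system at $t$.
- (iii) Near $x$, the map $\pi$ is flat, $\Delta$ contains no component and no codimension one singular point of $X_t$, and $(X_t,\Delta_t)$ is slc.

We then say that $\pi$ is *locally stable* at $x$. This condition is open, and it is preserved by base change and by fibre products over $T$.

### 2.2. The moduli functor

To avoid $\mathbb Q$-line bundles, we fix a sufficiently divisible index $e$, put $k=e/a$, and record $A=L^e$. The final choice of $e$ is made in Proposition 3.1.

**Definition 2.1.** A family of *framed varieties* over $T$ consists of a flat projective morphism $\pi\colon X\to T$ with geometrically reduced fibres of pure dimension $n$, a relatively ample line bundle $A$, and maps
$$s\colon(\Omega^n_{X/T})^{\otimes k}\to A,\qquad \eta\colon \operatorname{Sym}^e\mathbb C^r\otimes\mathcal O_X\to A.$$
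The *base locus* $\operatorname{Bs}\subseteq X$ is the closed set where $\eta$ vanishes.

**Definition 2.2.** A framed variety is *slc at $x$* if, near $x$, the map $s$ induces an isomorphism $\mathcal O(k(K_X+\Delta))\cong A$ for some slc pair $(X,\Delta)$. It is *quasi-stable* if it is slc at every point of $\operatorname{Bs}$.

Framed varieties form an algebraic stack $\mathcal P$, locally of finite type and with affine diagonal, since $\mathcal P$ is affine over an open substack of the stack of polarised schemes. The group $G=\mathrm{GL}_r$ acts on $\mathcal P$.

After shrinking $S$, choose an isomorphism $\mathcal O(k(K+\Delta))\cong\mathcal O(eH)$ and a basis of $V$. This gives a morphism $S\times G\to\mathcal P$. Let $\mathcal P^{\rm main}$ be the reduced closure of its image, and set
$$Y=\{\text{quasi-stable points of }\mathcal P^{\rm main}\},\qquad\mathcal Q=[Y/G].$$

On $\mathcal P^{\rm main}$, the functional $\eta$ is at each point of $X$ the $e$-th power of a linear functional, because this is a closed condition. We may therefore speak of sections $\eta_v$ of $L=A/e$, for $v\in V=\mathbb C^r$. Their orders of vanishing are those of $\eta(v^e)$ divided by $e$. They define a morphism $X\setminus\operatorname{Bs}\to\mathbb P^{r-1}$, under which $\mathcal O(e)$ pulls back to $A$.

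**Lemma 2.3.** *Consider a family of framed varieties over a smooth variety $T$, whose general fibre is normal and irreducible with $s\neq0$. Then $X$ is normal, and $s$ defines an effective $\mathbb Q$-divisor $\Delta$ with $\mathcal O(k(K_{X/T}+\Delta))\cong A$. A fibre is slc at $x$ if and only if $(X,\Delta)\to T$ is locally stable at $x$.*

*Proof.* The fibres are reduced and the generic one is normal, so $X$ satisfies Serre's criterion and $\pi$ is smooth in codimension one. Hence $s$ is a section of $A\otimes\omega_{X/T}^{[-k]}$. Call its divisor $k\Delta$.

Suppose that $X_t$ is slc at $x$. Near $x$, the section $s$ is non-zero on every component of $X_t$. At a codimension one node of $X_t$, the sheaf $\omega_{X/T}$ is invertible and $s$ restricts to a generator, so $\Delta$ avoids the node. Thus (iii) holds. The converse follows by restriction. ∎

Apply the lemma to a resolution of a smooth chart of $\mathcal P^{\rm main}$. Since $\pi$ is proper, it shows that $Y$ is open in $\mathcal P^{\rm main}$. So is the locus $Y^{\rm slc}\subseteq Y$ of objects that are slc everywhere.

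### 2.3. Comparing two models

A quasi-stable model has the smallest section ring among all models on which $s$ and $\eta$ are regular.

**Lemma 2.4.** *Let $(C,0)$ be a smooth pointed curve. Let $(X,A)$ and $(X',A')$ be normal varieties with line bundles, flat and projective over $C$. Suppose that they are identified over $C\setminus0$, where they carry maps $s$ and $\eta$. Assume that:*

1. *$s$ and $\eta$ extend to $X$, and $(X,\Delta+X_0)$ is lc near $\operatorname{Bs}\cap X_0$ (if $s=0$, we require this set to be empty);*
2. *$X'_0$ is reduced, and $s$ and $\eta$ are regular at its generic points.*

*Then $\pi_*A^j\subseteq\pi'_*A'^j$ for all $j\geq0$.*

*Proof.* Take a common resolution $p\colon W\to X$, $q\colon W\to X'$. Write $q^*A'=p^*A+D$, with $D$ supported over $0$. Since $X'$ is normal, it is enough to prove $\operatorname{coeff}_ZD\ge0$ for every component $Z$ of $X'_0$.

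If the centre of $Z$ on $X$ is not contained in $\operatorname{Bs}$, some section in the image of $\eta$ generates $p^*A$ at the generic point of $Z$. That section is regular for $A'$, which gives the claim.

Otherwise use $s$ to write $p^*A=k(K_{W/C}+\Delta_W)$ and $q^*A'=k(K_{W/C}+\Delta'_W)$. Then $D=k(\Delta'_W-\Delta_W)$. Regularity of $s$ gives $\operatorname{coeff}_Z\Delta'_W\ge0$. Log canonicity gives $\operatorname{coeff}_Z(\Delta_W+W_0)\le1$, so $\operatorname{coeff}_Z\Delta_W\le0$. ∎

## 3. Properness

We construct all limits at once, over a proper base. The contraction is supplied by the following result.

**Fact** (Hashizume [Has25, Theorem 1.2, Corollary 1.4]). *Let $W\to B$ be a projective morphism of normal quasi-projective varieties. Let $(W,\Theta)$ be a pair with $\Theta\geq0$, and let $A_1$ be relatively ample, with $K_W+\Theta+A_1$ relatively pseudoeffective. If the relative stable base locus of $K_W+\Theta+A_1$ is disjoint from the non-lc locus of $(W,\Theta)$, then some MMP for this divisor over $B$ ends with a model on which it is relatively semiample.*

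**Proposition 3.1** (existence of limits). *For a suitable $e$, there is a family of quasi-stable framed varieties over a smooth projective variety $B$ inducing a dominant morphism $B\to Y$. We may assume that $A$ is very ample on all fibres, and that its positive powers have no higher cohomology on them.*

*Proof.* **Step 1: a toroidal model.** Compactify the family over $S\times G$ to a morphism of projective varieties $X_1\to B_1$. Through $s$, the image of $\eta$ is a finite-dimensional $\mathbb C$-vector space $\Lambda$ of rational relative $k$-canonical forms. After blowing up $X_1$, it defines a morphism to a projective space. Write $M$ for the pullback of the hyperplane class, on any model.

Fix $0\ne\sigma\in\Lambda$. Choose a dense open subset of $X_1$ which is smooth over $B_1$, lies in the original family, avoids $\Delta$, and on which $\sigma$ generates both $\omega^k$ and $\mathcal O(M)$. By [AK00, Theorem 2.1] and [ADK13, Theorem 1.1], projective modifications of source and target give a toroidal morphism $f\colon(W,\partial W)\to(B,\partial B)$ whose interior embeds in this open set. Put $K^{\log}=K_W+\partial W-f^*(K_B+\partial B)$. Taking the divisor of $\sigma$, we get
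$$kK^{\log}\sim M+R,$$
where $R$ is a Cartier divisor supported on $\partial W$. After the normalised blow-up of the monomial fractional ideal $\mathcal O+\mathcal O(R)$, we have $R=R_+-P$, with $R_+$ and $P$ effective and *disjoint*.

Now proceed as in [AK00, §§4–5]. First subdivide, so that $f$ is equidimensional and $B$ is smooth. Next take the normalised pullback along a Kawamata cover, having added its branch locus to the boundary, so that $f^*\partial B$ becomes reduced. Finally triangulate without adding rays, so that $W$ is $\mathbb Q$-factorial.

These operations preserve logarithmic smoothness, also in the presence of horizontal boundary divisors, and $K^{\log}$ is compatible with all of them. At the end $K^{\log}=K_{W/B}+\partial^h$, where $\partial^h$ is the horizontal boundary. By criterion (ii), $(W,\partial^h)\to B$ is locally stable.

**Step 2: the boundary.** The generic fibre of $f$ has a birational morphism $\rho$ to the generic member $(X,\Delta)$ of our family. On it, write
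$$K+\Gamma=\rho^*(K_X+\Delta)+E,$$
with $\Gamma$ and $E$ effective without common components. Their closures in $W$ are supported on $\partial^h$, and $\Gamma\le\partial^h$. Set $F=R_+-k(\partial^h-\Gamma)$. Then
$$D:=k(K_{W/B}+\Gamma)+P\sim M+F.$$
On the generic fibre, $\Lambda$ consists of sections of $k(K+\Gamma)$, so the horizontal part of $R$ is at least $k(\partial^h-\Gamma)$. Therefore $P$ is vertical and $0\le F\le R_+$. In particular $F\cap P=\emptyset$, and $\Lambda$ generates $\mathcal O(D)$ away from $F$.

By local stability, every lc centre of $(W,\Gamma)$ dominates $B$. Since $(W,\partial^h)$ is lc, no such centre lies in $\operatorname{Supp}(\partial^h-\Gamma)\supseteq \operatorname{Supp}E$. So the lc places of $(W,\Gamma)$ are lc places of the plt pair $(X,\Delta)$, that is, components of $\lfloor\Delta\rfloor$.

**Step 3: the contraction.** The map $\rho$ is an isomorphism at the generic points of these components, and $K_X+\Delta$ is ample. Hence $D\sim_{\mathbb Q,B}A_1+E_1$, where $A_1$ is relatively ample and $E_1\geq0$ contains no lc centre of $(W,\Gamma)$. For small rational $\tau>0$,
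$$(\tfrac1k+\tau)D\sim_{\mathbb Q,B}K_W+\Theta+\tau A_1,\qquad\Theta=\Gamma+\tfrac1kP+\tau E_1.$$
The non-lc locus of $(W,\Theta)$ lies in $P$, while the stable base locus of $D$ lies in $F$. By the Fact, $D$ has an ample model $\pi\colon\mathcal X\to B$. The birational contraction $\phi\colon W\dashrightarrow\mathcal X$ is a morphism away from $F$.

Put $\Delta_{\mathcal X}=\phi_*(\Gamma+P/k)$ and $A=\phi_*D=k(K_{\mathcal X/B}+\Delta_{\mathcal X})$. Replacing $e$ by a multiple, and $s,\eta$ by their powers, we may assume that $A$ is Cartier. The maps $s$ and $\eta$ are regular on $\mathcal X$, and the generic fibre is the generic framed member of our family.

**Step 4: the fibres.** On a common resolution, with maps $p$ to $W$ and $q$ to $\mathcal X$, we have $p^*D=q^*A+E'$ with $E'\ge0$. Thus $q^{-1}(\operatorname{Bs})\subseteq p^{-1}(F)$, and $U=\mathcal X\setminus\phi(P)$ is a neighbourhood of $\operatorname{Bs}$. Over $U$,
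$$q^*(K_{\mathcal X}+\Delta_{\mathcal X})=p^*(K_W+\Gamma)-E'/k.$$
By criterion (i), $(U,\Delta_{\mathcal X})\to B$ is locally stable. The fibres of $\phi(P)\to B$ have dimension at most $n$, so $\pi$ is equidimensional.

We claim that $\pi$ is smooth at the generic point of every component $Z$ of every fibre $\mathcal X_b$. This is clear if $Z$ meets $U$. Otherwise $Z$ is the image of a component of $W_b$ contained in $P$. A general point of that component is isolated in its $\phi$-fibre. By Zariski's main theorem $\phi$ is an open immersion there, and the claim follows.

**Step 5: flattening.** Embed $\mathcal X$ in a projective space $\mathbb P$. Reduced equidimensional schemes finite over $\mathbb P$, with fixed Hilbert polynomial, form a proper stack with finite diagonal [AlK10]. So there is a smooth projective alteration $B'\to B$ over which the generic fibre extends to a flat family $\mathcal X'\to B'$ with reduced fibres, finite over $\mathbb P\times B'$.

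As in Lemma 2.3, $\mathcal X'$ is normal. It is therefore the normalisation of the main component of $\mathcal X\times_BB'$. The finite map $\mathcal X'\to\mathcal X\times_BB'$ is an isomorphism wherever $\pi$ is flat with reduced fibres. By Step 4, this includes $U$ and the generic points of all fibres.

Pull back $A$ and $\eta$. The map $s$ is defined in codimension one on $\mathcal X'$, hence everywhere. The fibres are unchanged near $\operatorname{Bs}$, so they are quasi-stable. Rename $B'$ as $B$, and multiply $e$ once more to obtain the last assertion. ∎

We fix $e$ and $B$ from now on.

**Theorem 3.2.** *$Y$ is an irreducible proper Deligne–Mumford stack, and $B\to Y$ is surjective.*

*Proof.* The diagonal of $Y$ is affine. Its properness can be tested on smooth curves whose generic point maps to a given dense open substack, so we may take the general fibre to be a member of our family. Given two quasi-stable extensions, Lemmas 2.3 and 2.4 apply in both directions. The section rings then coincide, and so do the extensions.

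Hence the diagonal is finite, and $Y$ is a separated Deligne–Mumford stack. The image of $B$ is closed and dense, so it is all of $Y$. Therefore $Y$ is proper. ∎

We shall also need families contained in the boundary.

**Lemma 3.3.** *Let $X\to C$ be the pullback of the family on $B$ to a smooth curve. Let $Z$ be the normalisation of a component of $X$ on which $s\ne0$. Then $Z\to C$ has reduced fibres, $A=k(K_{Z/C}+\Delta_Z)$ with $\Delta_Z\geq0$, and $(Z,\Delta_Z)\to C$ is locally stable near $\operatorname{Bs}$.*

*Proof.* The first claim holds because $X\to C$ is smooth at the generic points of its fibres.

The total space over $B$ is normal, so $s$ extends to a map $\omega_\pi^{\otimes k}\to A$ on the locus where $\pi$ is Cohen–Macaulay. This locus contains the codimension one points of all fibres, and on it $\omega_\pi$ commutes with base change. Pulling back to $C$ and composing with the trace of the normalisation gives $\Delta_Z\ge0$.

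Near $\operatorname{Bs}$, the pair $(X,\Delta+X_t)$ is slc for every $t\in C$, by base change. Its normalisation is therefore lc. ∎

## 4. Projectivity

The usual semipositivity theorems do not apply to our families. We combine Viehweg's fibre product trick with the cone theorem for arbitrary pairs.

**Fact** (Ambro, Fujino [Fuj11, Theorem 1.1]). *For a normal projective pair $(Z,\Delta)$ with $\Delta\ge0$, the cone $\overline{NE}(Z)$ is generated by its $(K+\Delta)$-non-negative part, the image of the cone of curves of the non-lc locus, and $(K+\Delta)$-negative rational curves.*

**Proposition 4.1.** *For every smooth projective curve $C\to Y$, the bundle $A$ is nef on the total space of the corresponding family.*

*Proof.* After a finite cover, $C$ has genus $g\ge1$ and maps to $B$. On a component disjoint from $\operatorname{Bs}$, the bundle $A$ is generated by $\eta$. Let $Z$ be the normalisation of any other component, so that Lemma 3.3 applies.

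Write $D=K_{Z/C}+\Delta_Z=A/k$, and let $\Phi$ be the class of a fibre. Let $\tau\ge0$ be minimal such that $D+\tau\Phi$ is nef. The $j$-th fibre power $Z_j$ of $Z$ over $C$ is normal, and
$$D_j:=\sum_i\operatorname{pr}_i^*D=K_{Z_j/C}+\Delta_j,\qquad\Delta_j\ge0.$$
If $U\supseteq\operatorname{Bs}$ is the locally stable locus of $Z$, then $(Z_j,\Delta_j)$ is lc on the fibre power of $U$. So a curve in the non-lc locus has one projection disjoint from $\operatorname{Bs}$, on which $D$ is non-negative. Hence $D_j+(j-1)\tau\Phi$ is non-negative on every such curve.

Rational curves on $Z_j$ are vertical, hence $(K+\Delta_j)$-positive. The cone theorem now shows that $D_j+b\Phi$ is nef for $b=\max\{2g-2,(j-1)\tau\}$. Restricting to the diagonal gives
$$j\tau\le\max\{2g-2,(j-1)\tau\}\quad\text{for all } j.$$
Therefore $\tau=0$. ∎

Consider on $Y$ the vector bundles $\mathcal E_j=\pi_*A^j$ and $\mathcal E=\mathcal E_1$, and the line bundle
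$$\kappa_A=\bigotimes_{i=0}^{n+1}(\det R\pi_*A^i)^{(-1)^{n+1-i}\binom{n+1}{i}}.$$
By Riemann–Roch, the degree of $\kappa_A$ on a curve is $A^{n+1}$. So $\kappa:=\kappa_A/e^{n+1}$ is nef. We do not claim that $\mathcal E$ is nef. Instead we bound its slopes from above.

**Lemma 4.2.** *$\mathcal E^\vee\otimes\kappa_A$ is nef.*

*Proof.* Let $C\to Y$ be a smooth projective curve, with family $X$. A line subbundle of $\mathcal E|_C$ of degree $d$ gives an effective divisor of class $A-d\Phi$ on some component $Z$ of $X$. Since $A$ is nef,
$$d\,(A^n\cdot\Phi\cdot Z)\le A^{n+1}\cdot Z\le A^{n+1}.$$
As $A^n\cdot\Phi\cdot Z$ is a positive integer, $d\le\deg\kappa_A$. ∎

**Fact** (Kollár's ampleness lemma [Kol90, 3.9]). *On a proper scheme, let $\mathcal W$ be a nef vector bundle with reductive structure group, and let $\mathcal R$ be a quotient bundle. Suppose that the classifying map to the set of orbits in the Grassmannian has finite fibres, and that the stabilisers are finite modulo scalars. Then $\det\mathcal R$ is ample.*

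**Theorem 4.3.** *The coarse space of $Y$ is projective. For $j\gg0$, some product $\vartheta$ of powers of $\det\mathcal E_1$, $\det\mathcal E_j$ and $\kappa_A$ is ample.*

*Proof.* Since $A$ is very ample on the fibres, the Jacobian map $\pi^*\bigwedge^{n+1}\mathcal E\to\Omega^n_\pi\otimes A^{n+1}$ is surjective. Hence $s$ is determined by the map $(\bigwedge^{n+1}\mathcal E)^{\otimes k}\to\mathcal E_{k(n+1)+1}$ that it induces.

Take $j$ so large that $\operatorname{Sym}^j\mathcal E\to\mathcal E_j$ is surjective and its kernel cuts out every fibre. Multiplication, $\eta$ and $s$ give a surjection
$$\mathcal F=\operatorname{Sym}^j\mathcal E\ \oplus\ \big(\operatorname{Sym}^e\mathbb C^r\otimes\operatorname{Sym}^{j-1}\mathcal E\big)\ \oplus\ \big((\textstyle\bigwedge^{n+1}\mathcal E)^{\otimes k}\otimes\operatorname{Sym}^{j-k(n+1)-1}\mathcal E\big)\longrightarrow\mathcal E_j.$$
Let $\mathcal K$ be its kernel. Each summand has degree at most $j$ in $\mathcal E$, so $\mathcal W=\mathcal F^\vee\otimes\kappa_A^j$ is nef by Lemma 4.2. It has structure group $\mathrm{GL}_{\operatorname{rk}\mathcal E}\times\mathbb G_m$, the second factor acting by scalars. It surjects onto $\mathcal R=\mathcal K^\vee\otimes\kappa_A^j$.

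The subspace $\mathcal K_y\subseteq\mathcal F_y$ recovers the object $y$. Indeed, its intersection with the first summand gives $(X,A)$ and identifies $\mathcal F_y/\mathcal K_y$ with $H^0(A^j)$. The other two summands then give $\eta$ and $s$.

So the classifying map is injective on isomorphism classes, and the stabiliser of $\mathcal K_y$ in $\mathrm{GL}(\mathcal E_y)$ is the finite group $\operatorname{Aut}(y)$. Apply the ampleness lemma on a finite cover of $Y$ by a scheme. It shows that $\vartheta=\det\mathcal R$ is ample. ∎

## 5. The new moduli spaces

The classes $\kappa$ and $\vartheta$ depend only on $(X,A)$, so they are naturally $G$-linearised. The class $\lambda$ is the determinant of the tautological rank $r$ bundle on $\mathcal Q$.

Fix $y\in Y$, a basis $v_i$ of $V$, and integers $w=(w_i)$. The rescaled frame $t^{-w_i}\eta_{v_i}$ defines a map $\mathbb G_m\to Y$. After a base change $t=u^b$ it extends over $0$. Gluing with the constant family at infinity gives a map $\mathbb P^1\to\mathcal Q$, with total space $(\mathcal X,\mathcal L)$. The Hilbert–Mumford weight of a linearised class is its degree on this $\mathbb P^1$, divided by $b$. In particular,
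$$\mu^\kappa(y,w)=\mathcal L^{n+1}/b,\qquad\mu^\lambda(y,w)=\sum w_i.$$
We call $y$ *numerically $c$-semistable* if $\mu^\kappa\ge c\mu^\lambda$ for all bases and all weights.

**Lemma 5.1.** *There is a finite set of linear forms on the span of $\kappa,\vartheta,\lambda$ with the following property. For each $y$, the condition that $\mu(y,w)\geq0$ for all bases and all $w\neq0$ is the non-negativity of a subset of these forms. The same holds with strict inequalities.*

*Proof.* Embed the coarse space by a power of $\vartheta$, and fix a maximal torus of $G$. Only finitely many weight polytopes occur. On a maximal cone of the normal fan of such a polytope, $\mu$ is linear in $w$, and is given by the character of the line bundle on a component of the fixed locus. There are finitely many such components. It suffices to test the generators of a pointed refinement of each fan. ∎

**Definition 5.2.** Fix a small rational $\varepsilon>0$, and put $\kappa_\varepsilon=(1-\varepsilon)\kappa+\varepsilon\vartheta$, an ample class. For $c\in\mathbb Q$, let $Y^{ss}(c)$ be the preimage in $Y$ of the GIT semistable locus of $\kappa_\varepsilon-c\lambda$. Set
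$$\mathcal M(c)=[Y^{ss}(c)/G].$$

The GIT quotient $M(c)$ of the coarse space is a projective good moduli space for $\mathcal M(c)$.

*Remark 5.3.* Let $\theta>0$. If $\varepsilon$ is small enough, every point of $\mathcal M(c)$ is numerically $c'$-semistable for some $c'$ with $|c-c'|\le\theta$. Indeed, the inequalities of Lemma 5.1 have the form $c\le x+O(\varepsilon)$, $c\ge x'+O(\varepsilon)$ or $x''\geq O(\varepsilon)$, with $x,x',x''$ in a fixed finite set. For small $\varepsilon$ they force $x'\le x$ and $x''\ge0$.

*Proof of the Theorem.* By Lemma 5.1, each point is semistable on a closed interval of values of $c$, with endpoints in a finite set of rational numbers. This gives the walls and the open immersions. Since $Y$ is irreducible, $\mathcal M(c)$ is non-empty exactly on the interval of the general point.

We use an elementary observation. Let $\mathbb G_m$ act on an irreducible projective variety with an ample linearised bundle, and let $F$ be the closure of the set of limits of general points. Then $F$ is the intersection of the variety with an extremal weight space. If that weight is zero, the semistable points are those with limit in $F$, and the quotient is $F$. We apply this to the centre of $G$.

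*The left end.* On $Y^{\rm slc}$, scaling $\eta$ to zero has limit $(X,A,s,0)$. So $F=\{\eta=0\}$. Since $Y^{\rm slc}$ is an invariant open set containing $F$, it is the whole attracting set. The central weight of $\kappa_\varepsilon$ on $F$ is zero, and $\mathrm{SL}_r$ acts trivially on $F$. Therefore $Y^{ss}(c)$ is empty for $c<0$, we have $Y^{ss}(0)=Y^{\rm slc}$, and $M(0)$ is the coarse space of $F$.

The stack $F$ parametrises the stable pairs that are limits of our family. It is the KSBA compactification, with reduced structure and fixed index, as in [KP17]. (The usual variants of the KSBA functor give the same normalisation.)

*The first chamber.* Let $0<c\ll1$, so that $Y^{ss}(c)\subseteq Y^{\rm slc}$. If $\eta_{v_1}=0$, the weights $(1,0,\dots,0)$ destabilise $y$.

Suppose instead that $y\in Y^{\rm slc}$ and that $\eta_v\ne0$ for all $v\neq0$. If $\mu^{\kappa_\varepsilon}(y,w)=0$, the limit is again $0$-semistable, hence slc. The underlying family of stable pairs is then constant, by separatedness. Regularity of $t^{-w_i}\eta_{v_i}$ forces $w_i\le0$ for all $i$, so $\mu^\lambda<0$ when $w\neq0$. By Lemma 5.1, $y$ is stable.

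The general point of $Y$ is thus stable for small $c>0$, and it is semistable at $c_N$. By linearity it is stable on all of $(0,c_N)$. This proves (1) and (2).

*The right end.* Assume the hypotheses of (3). The locus where $\operatorname{Bs}=\emptyset$ is open and dense. On it,
$$(X,A,s,t^{-e}\eta)\cong(X,A,t^es,\eta)\longrightarrow(X,A,0,\eta)\qquad\text{as } t\to0.$$
Hence the other extremal component is $F'=\{s=0\}$.

At a point of $F'$, the weights $(1,\dots,1)$ give the family $(X\times\mathbb P^1,L\boxtimes\mathcal O(1))$. So $\mu^\kappa=(n+1)H^n$ and $\mu^\lambda=r$. The weight $\mu^\vartheta$ is positive, being the degree of $\vartheta$ on a general orbit of the centre. In Definition 5.2 we rescale $\vartheta$ so that this weight also equals $(n+1)H^n$.

Put $c_\infty=(n+1)H^n/r$. By the observation, $\mathcal M(c)$ is empty for $c>c_\infty$, and $M(c_\infty)=F'/\!/_{\kappa_\varepsilon}\mathrm{SL}_r$.

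The points of $F'$ are finite maps $X\to\mathbb P^{r-1}$. Their Chow forms give an equivariant morphism $F'\to\operatorname{Chow}(\mathbb P^{r-1})$, under which $\mathcal O(1)$ pulls back to $\kappa$ [KM76]. By Lemma 5.1, for small $\varepsilon$ the semistable points of $F'$ have Chow semistable cycles, and the points with Chow stable cycles are stable for $\mathrm{SL}_r$. So $c_N=c_\infty$, and we obtain a surjection $M(c_N)\to M^{\rm Chow}$. It sends a general member to its cycle, which proves (3). ∎

*Proof of the Corollary.* Take $H=K$, $H=\mathcal O(1)$ and $H=\nu K$ respectively, with the complete linear series. Non-hyperelliptic canonical curves are linearly stable by Clifford's theorem, hence Chow stable [Mum77, Theorem 4.12]. Smooth hypersurfaces of degree at least three are classically stable. A canonically polarised manifold is Chow stable for $\nu\gg0$, by the Aubin–Yau theorem and [Don01]. In each case the general variety and its cycle determine one another. ∎

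## 6. Tails and singularities

To destabilise an object we need not find its quasi-stable degeneration, because any degeneration of its normalisation bounds the weight.

**Proposition 6.1.** *Let $y$ be numerically $c$-semistable. Let $(\mathcal X',\mathcal L')\to\mathbb P^1$ be a normal flat projective family, with $\mathcal L'$ relatively nef, identified with the constant family $(X^\nu,L)$ away from $0$. Suppose that, after a normalised base change making $\mathcal X'_0$ reduced, $s$ and all the $t^{-w_i}\eta_{v_i}$ are regular at the generic points of $\mathcal X'_0$. Then*
$$\mathcal L'^{\,n+1}\ge c\sum w_i.$$

*Proof.* Let $(\mathcal X,\mathcal L)$ be the family computing $\mu(y,w)$. After a common finite base change, Lemmas 3.3 and 2.4 apply to each component of its normalisation. Since $\mathcal L$ is relatively ample, the inclusion of section rings gives $\mathcal L'=\mathcal L+D$ on a common resolution, with $D$ effective and vertical. Then
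$$\mathcal L'^{\,n+1}-\mathcal L^{n+1}=\sum_{i=0}^nD\cdot\mathcal L^i\cdot\mathcal L'^{\,n-i}\ge0.\qquad∎$$

On the components of $X^\nu$ where $s\ne0$, write $aL=K+\Delta^\nu$. The divisor $\Delta^\nu$ includes the conductor.

**Corollary 6.2.** *Let $y$ be numerically $c$-semistable, and let $T$ be a union of components of $X^\nu$.*

(a) *If $s=0$ on $T$, then $(n+1)L^n\cdot T\le c\dim(V|_T)$.*

*Suppose instead that $s\neq0$ on every component of $T$. Let $P=\sum p_iP_i$, with $p_i>0$, be a $\mathbb Q$-Cartier divisor on $T$ such that $L-P$ is nef. Let $\delta_i$ be the coefficient of $P_i$ in $\Delta^\nu$, and put*
$$I(P)=\sum_{j=0}^nL^j\cdot(L-P)^{n-j}\cdot T.$$

(b) *If $\delta_i\ge1$ for all $i$, then $I(P)\ge c\dim\{v:\eta_v\text{ vanishes along }P\text{ and outside }T\}$.*

(c) *If $\delta_i\ge1+ap_i$ for all $i$, then $(n+1)L^n\cdot T-I(P)\le c\operatorname{codim}\{v:\eta_v\text{ vanishes along }P\}$.*

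*Proof.* We use the constant family outside $T$. Let $\Phi$ be the fibre of $T\times\mathbb P^1$ over $0$.

For (a), take $\mathcal L'=L-\Phi$. Give weight $0$ to the kernel of $V\to V|_T$, and weight $-1$ to a complement.

For (b) and (c), take the normalised blow-up of the ideal $\mathcal O(-qP)+\mathcal O(-q\Phi)$, for $q$ sufficiently divisible, and call its exceptional divisor $qE$. The divisors $P-E$ and $\Phi-E$ are effective and disjoint. Hence $L-E$ is relatively nef, being equivalent over $\mathbb P^1$ both to $L+(\Phi-E)$ and to $(L-P)+(P-E)$.

The divisor $\Phi-E$ is the strict transform of $T\times0$, and $L+\Phi-E$ restricts to $L-P$ on it. Therefore
$$(L+\Phi-E)^{n+1}=I(P),\qquad(L-E)^{n+1}=I(P)-(n+1)L^n\cdot T.$$

The fibres of the blow-up have dimension at most one. So its exceptional components are the monomial valuations with $\operatorname{ord}t=1$ and $\operatorname{ord}P_i=1/p_i$. Along such a component, after the base change, $s$ has order $(\delta_i-1)/p_i$ for the polarisation $L+\Phi-E$, and order $(\delta_i-1)/p_i-a$ for $L-E$.

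For (b) use $L+\Phi-E$, with weight $1$ on the stated subspace and $0$ on a complement. For (c) use $L-E$, with weight $0$ on the stated subspace and $-1$ on a complement. ∎

We speak of the *canonical case* when $\Delta$ is reduced, $H=K_X+\Delta$, and $V=H^0(K_X)$.

**Theorem 6.3.** *Let $y$ be numerically $c$-semistable. If $c<1$, then $s$ is non-zero on every component of $X$. In the canonical case this holds for all $c<2$. Then $X$ is the special fibre of a normal degeneration $(\mathcal X,\Delta)\to C$ of members of the family, with $K_{\mathcal X/C}+\Delta$ relatively ample and $\mathbb Q$-Cartier, and $L$ is its restriction.*

*Proof.* A component on which $s=0$ avoids $\operatorname{Bs}$, so it is finite over $\mathbb P^{r-1}$. If it has degree $d$, then $V$ restricts to a space of dimension at most $d+n\le(n+1)d$. Corollary 6.2(a) gives $c\ge1$.

In the canonical case, choose a smooth curve $C\to Y$ through $y$ whose generic fibre is pulled back from our family. Its total space $\mathcal X$ is normal, and
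$$L=K_{\mathcal X/C}+\Delta+\sum b_iZ_i,\qquad b_i\ge0,$$
where the $Z_i$ are the components of $X$, and the horizontal divisor $\Delta$ lies in $\operatorname{Bs}$. Away from $\operatorname{Bs}$, the $n$-forms $\eta_v$ generate $L$, so there $L$ is a line bundle and the $b_i$ are integers.

Suppose that $b=\max b_i>0$. Among the components with $b_i=b$, let $T$ be a maximal union that is connected in codimension one. Put $d=L^n\cdot T$. Cutting with $n-1$ general members of $V$ gives a reduced connected curve $\Gamma\subseteq T$ of degree $d$. It lies in the special fibre of a surface $\mathcal S\to C$ which is normal near $\Gamma$.

Near $\Gamma$, adjunction gives $\omega_{\mathcal S/C}=L^n(-\sum b_iZ_i)$. If $t$ is a uniformiser, multiplication by $t^b$ maps $L^n$ to forms vanishing on all other components of the special fibre. This gives a map $L^n|_\Gamma\to\omega_\Gamma$ which is generically an isomorphism. So $H^0(\omega_\Gamma)\ne0$.

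Since $L|_\Gamma$ is ample and basepoint-free, we have $h^0(\omega_\Gamma\otimes L^{-1})<h^0(\omega_\Gamma)$. Riemann–Roch then gives $2\le h^0(\Gamma,L)\le d$. Each hyperplane section lowers $h^0$ by at most one, so
$$\dim(V|_T)\le d+n-1\le\tfrac12(n+1)d,$$
the last step being $(n-1)(d-2)\ge0$. Corollary 6.2(a) gives $c\ge2$. Hence for $c<2$ all the $b_i$ vanish. ∎

*Example 6.4 (curves).* In the canonical case, consider a numerically $c$-semistable pointed Gorenstein curve with $L=\omega(\Delta)$ and $V=H^0(\omega)$.

Let $T$ be a connected, nodally attached subcurve of genus $h\geq1$, with $\omega_T$ nef. Its *level* $\ell$ is its number of markings and attaching points. Part (b), with $P$ the sum of these points, gives
$$4h-4+\ell\ge ch.$$
Next take a singularity of genus $h$ with $b$ branches. Let $P$ be its conductor minus its reduced preimage, a divisor of degree $2h-2+b$. If $L-P$ is nef, part (c) gives
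$$2h-2+b\le ch.$$

*Example 6.5 (genus one).* Take curves of genus one with $l$ unordered markings, and let $1\le m<l$. With $\theta$ as in Remark 5.3, let $m+\theta<c<m+1-\theta$. We show that the points of $M(c)$ are exactly Smyth's $m$-stable curves.

Here $r=1$, so every component meets $\operatorname{Bs}$. Every object of $Y$ is therefore a Gorenstein curve with distinct smooth markings and $L=\omega(\Delta)$ ample. A smooth curve degenerates to the elliptic $l$-fold point with $\mu^\kappa=l$, so $\mathcal M(c)$ is non-empty for small $\varepsilon$.

By Example 6.4, the minimal elliptic subcurve of a semistable object has level greater than $m$, and an elliptic singularity has at most $m$ branches. Together with the ampleness of $L$, this implies $m$-stability [Smy11, Corollary 2.4, Lemma 3.5]. Conversely, any smoothing of an $m$-stable curve has a limit in $\mathcal M(c)$ after a base change. That limit is $m$-stable, so it is the given curve, because Smyth's stack is separated.

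*Example 6.6 (K3 tails).* In the canonical case with $\Delta=0$, let $X$ be a stable surface with $V=H^0(\omega_X)$. Suppose that it has a normal component $T$ with $K_T\sim0$, attached along a curve $D$. Part (b) says that numerical semistability forces $c\le D^2$.

The tail of the singularity $x^2+y^3+z^7$ is a hypersurface of degree $42$ in $\mathbb P(1,6,14,21)$, as in [GPSZ24], and it has $D^2=1/42$. So surfaces with this tail are already discarded for $c>1/42+\theta$, well inside the range of Theorem 6.3.
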